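\documentclass[DIV=14]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmabc}{Theorem}
\newtheorem{corabc}[thmabc]{Corollary}
\renewcommand{\thethmabc}{\Alph{thmabc}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
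\newcommand{\su}{\mathsf{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\title{The enumeration of finite $p$-groups is as wild as arithmetic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-4em}

\begin{abstract}
  \small
  Let $f(n,p)$ be the number of groups of order $p^n$.
  For fixed $n$ and almost all primes $p$, this number is a linear combination
  of traces of Frobenius on finitely many irreducible Galois representations,
  with rational functions of $p$ as coefficients.
  We prove that every irreducible representation found in the cohomology of a
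  smooth projective variety over $\QQ$ appears in this combination, up to a Tate
  twist, for all sufficiently large~$n$.
  In particular, for large $n$, no finite list of polynomials accounts for the
  values of $p\mapsto f(n,p)$.
\end{abstract}

\section{Introduction}
\label{s:intro}

\paragraph{Groups of prime-power order.}
Write $f(n,p)$ for the number of groups of order $p^n$, up to isomorphism.
Higman~\cite{Hig60b} conjectured that for each $n$, the function
$p\mapsto f(n,p)$ is polynomial on residue classes (PORC).
This is true for $n\le 7$~\cite{OVL05}, and it is true for all $n$ if one only
counts groups with central Frattini subgroup~\cite{Evs08}.
For arbitrary $n$, du Sautoy~\cite{dS00} expressed $f(n,p)$ by means of numbers
of $\FF_p$-points of varieties.

Rossmann~\cite{Ros22} showed that class numbers of unipotent groups over $\FF_q$
recover the point counts of all schemes modulo any given power of $q$.
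He also raised the possibility that du Sautoy's theorem describes the real
complexity of $f(n,p)$.
There is an essential difference between the two problems.
A unipotent group can be tailored to a given scheme, whereas $f(n,p)$ leaves
nothing to choose but $n$, and the contributions of different families of groups
might cancel.
We show that they do not.

\paragraph{Constituents.}
Fix a prime $\ell$.
By a \textbf{representation}, we mean a continuous finite-dimensional
representation of $\Gal(\bar\QQ/\QQ)$ over $\bar\QQ_\ell$ which is unramified at
almost all primes.
Let $\Frob_p$ denote geometric Frobenius.
For each $n$, there are irreducible representations $\rho_1,\dotsc,\rho_s$, none
a Tate twist of another, and nonzero rational functions $c_1,\dotsc,c_s$ over
$\QQ$ such that
\begin{equation}
  \label{eq:constituents}
  f(n,p) = \sum_{i=1}^s c_i(p)\cdot \tr(\Frob_p \mid \rho_i)
\end{equation}
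for almost all $p$; see \S\ref{s:counting}.
By Chebotarev's theorem, the $\rho_i$ are unique up to order and Tate twists.
We call them and their Tate twists the \textbf{constituents} of $f(n,\cdot)$.
The PORC conjecture asserts that all constituents are Tate twists of Dirichlet
characters.

\begin{question}
  Which representations are constituents of some $f(n,\cdot)$?
\end{question}

\paragraph{Main result: everything occurs.}

\begin{thmabc}
  \label{thm:main}
  Let $Y$ be a smooth projective variety over $\QQ$, and let $\rho$ be an
  irreducible subquotient of $H^i(Y_{\bar\QQ},\bar\QQ_\ell)$ for some $i$.
  Then $\rho$ is a constituent of $f(n,\cdot)$ for all sufficiently large~$n$.
\end{thmabc}

Conversely, each constituent is a Tate twist of such a $\rho$, by
\S\ref{s:counting} and resolution of singularities.
Theorem~\ref{thm:main} thus answers the question completely.
For example, every Artin character, the number of points of any given elliptic
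curve over $\QQ$, and Ramanujan's $\tau(p)$ all enter into
\eqref{eq:constituents} once $n$ is large enough.

It follows that $f(n,\cdot)$ is not PORC for large $n$.
More importantly, the conjecture cannot be repaired by replacing residue classes
by Frobenius sets, or by any other finite partition of the primes.

\begin{corabc}
  \label{cor:main}
  Let $n$ be sufficiently large.
  Then there are no polynomials $g_1,\dotsc,g_s$ over $\QQ$ such that
  $f(n,p)\in\{g_1(p),\dotsc,g_s(p)\}$ for almost all primes $p$.
\end{corabc}

\begin{rem}
  We do not estimate how large $n$ has to be.
  Theorem~\ref{thm:main} isolates $\rho$ among the constituents of $f(n,\cdot)$.
  It does not assert that $\#Y(\FF_p)$ is a linear combination of the functions
  $f(n,\cdot)$ themselves.
\end{rem}

\paragraph{Related work.}
Du Sautoy and Vaughan-Lee~\cite{dSVL12} found groups of order $p^9$ whose
numbers of immediate descendants of order $p^{10}$ are not PORC.
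These numbers are still given by finitely many polynomials; see \cite{SV21} for
the role of Frobenius sets in such examples.
Du Sautoy and Lee~\cite{dSL26} recently exhibited non-PORC behaviour in the
normal subgroup growth of the free nilpotent group of class $8$ on two
generators.
These results leave open whether such phenomena survive in $f(n,p)$.
The model for Theorem~\ref{thm:main} is the work of Belkale and
Brosnan~\cite{BB03} on graph hypersurfaces.
Like theirs, our proof ends with an appeal to Mn\"ev's universality
principle~\cite{Mne88}.

Higman~\cite{Hig60a} and Sims~\cite{Sim65} proved that
$\log_p f(n,p)\sim \frac2{27}n^3$; see \cite{BNV07} for an exposition and
\cite{Ner87} for Lie algebras.
Finer asymptotics are the subject of the recent preprints \cite{LQ26,SX26}.
We need a structural version of such estimates for varieties of Lie algebras,
and we prove it from scratch.

\paragraph{Overview.}
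In \S\ref{s:counting}, we replace groups by Lie algebras equipped with an
automorphism.
In \S\ref{s:dimension}, we show that all families of these of nearly maximal
dimension differ from Higman's class-$2$ families by a bounded amount.
In \S\ref{s:separation}, we expand $f(n,\cdot)$ according to this difference.
The outcome is that $f(n,\cdot)$ inherits all constituents of a two-parameter
family of counting functions $\sm(r,k)$.
In \S\ref{s:cores}, we gain arbitrarily many further parameters, one at a time,
by specialising $q$ to roots of unity.
Each of them records a corank at a marked point of a projective space.
In \S\ref{s:proof}, we prescribe these coranks so as to single out an arbitrary
line arrangement, and we deduce our main results.

\subsection*{\textit{Notation}}

Schemes are separated and of finite type over $\ZZ$, and ``$\subset$'' allows
equality.
We write $\gamma_m = \prod_{i<m}(q^m-q^i)$ for the order of $\GL_m(\FF_q)$, and
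$\mu_m = (-1)^m q^{\binom m2}$ for the M\"obius function of the lattice of
subspaces of $\FF_q^m$.
Degrees are degrees in $q$, taken in $\QQ(q)\subset \QQ(\!(q^{-1})\!)$.
The centre of a Lie algebra $L$ is $\fz(L)$.

\section{Multiplicities from counting problems}
\label{s:counting}

\subsection{Counting functions}

From now on, we fix $\rho$ as in Theorem~\ref{thm:main}.
We identify two functions of a prime power $q$ if they agree outside of finitely
many characteristics.
Let $\fX$ be the $\QQ(q)$-span of the functions $\#Y\colon q\mapsto \#Y(\FF_q)$
for all schemes $Y$.
By spreading out, constructible sets over $\QQ$ also define elements of $\fX$.
Using square brackets for Jordan--H\"older multiplicities, put
\[
  (\#Y)_\rho = \sum_{i,j} (-1)^i\,
  \bigl[H^i_c(Y_{\bar\QQ},\bar\QQ_\ell):\rho(-j)\bigr]\, q^j .
\]
By Grothendieck's trace formula and Chebotarev's theorem (see \cite{Ser12}),
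this extends to a well-defined $\QQ(q)$-linear map $\fX\to\QQ(q)$,
$h\mapsto h_\rho$.
We apply it coefficientwise to Laurent polynomials over $\fX$, and we call $h$
\textbf{$\rho$-free} if $h_\rho = 0$.
Deligne's theory of weights~\cite{Del80} gives
\begin{equation}
  \label{eq:degree}
  \deg\, (\#Y)_\rho \le \dim Y_\QQ .
\end{equation}
It also shows that the variety in Theorem~\ref{thm:main} is not $\rho$-free,
since $\rho$ occurs in only one of its cohomology groups.

\subsection{Roots of unity}

Let $e$ be an odd prime and let $\zeta\in\bar\QQ_\ell$ be a primitive $e$th root
of unity.
Let $T\subset\SL_e$ be the diagonal torus and let $\sigma\in \SL_e$ be the
matrix of an $e$-cycle.
For a variety $Y$ over $\QQ$ with an action of $\langle\sigma\rangle$, let
$H^i_c(Y)_\omega$ be the $\omega$-eigenspace of $\sigma$ on
$H^i_c(Y_{\bar\QQ},\bar\QQ_\ell)$, and put
\[
  \langle Y\rangle = \sum_{i,j,\omega}(-1)^i\,
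  \bigl[H^i_c(Y)_\omega:\rho(-j)\bigr]\,\omega\,\zeta^j .
\]
This is additive over $\sigma$-stable constructible subsets.
It vanishes if $Y$ has a finite constructible partition whose parts are permuted
freely by $\sigma$.
It equals $(\#Y)_\rho(\zeta)$ if $\sigma$ acts trivially on cohomology.
The next lemma is a cohomological form of a familiar fixed-point congruence for
Singer cycles; cf.\ the generic Sylow theory of \cite{BM92}.

\begin{lemma}
  \label{lem:localise}
  If $\SL_e$ acts on a variety $Y$ over $\QQ$, then
  $(\#Y)_\rho(\zeta) = \langle Y^T\rangle$.
\end{lemma}
\begin{proof}
  As $\SL_e$ is connected, $(\#Y)_\rho(\zeta) = \langle Y\rangle$.
  Partition $Y\setminus Y^T$ according to the stabiliser $S\subsetneq T$.
  Only finitely many $S$ occur, and the parts with ${}^\sigma S\ne S$ are
  permuted freely.
  If ${}^\sigma S = S$, then $S$ is finite, because $\sigma$ acts irreducibly on
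  the rational character space of $T$.
  By Rosenlicht's theorem and Noetherian induction, the corresponding part is a
  disjoint union of $\sigma$-stable $T/S$-torsors $\pi\colon Y'\to Y''$.
  The sheaves $R^i\pi_!\bar\QQ_\ell$ are constant with fibres $H^i_c(T/S)$.
  The Leray spectral sequence thus gives
  $\langle Y'\rangle = (1+\zeta+\dotsb+\zeta^{e-1})\langle Y''\rangle = 0$.
\end{proof}

\subsection{From groups to Lie algebras}

An \textbf{object} over a field $\FF$ is a finite-dimensional nilpotent Lie
algebra $L$ over $\FF$, together with a nilpotent linear map $t$ satisfying
$t[x,y]=[tx,y]$ and an automorphism $g$ which commutes with~$t$.
The \textbf{mass} of a class of objects over $\FF_q$ is
$\sum 1/\lvert\Aut(L,t,g)\rvert$, summed over isomorphism types.
In dimension $n$, this is the number of such structures on $\FF_q^n$ divided by
$\gamma_n$.
Let $f_n\in\fX$ be the mass of all objects of dimension $n$.

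\begin{lemma}
  \label{lem:transfer}
  For each $n$, we have $f(n,p) = f_n(p)$ for almost all primes $p$.
\end{lemma}
\begin{proof}
  For $p>n$, the Lazard correspondence~\cite{Laz54} shows that $f(n,p)$ counts
  the nilpotent Lie algebras of length $n$ over $\ZZ_p$.
  By the orbit-counting lemma, $f_n(p)$ counts those over $\FF_p[\![t]\!]$.
  Let $\mathfrak o$ be either ring and let $\pi$ be a uniformiser.
  The number of isomorphism types with underlying module
  $M=\bigoplus \mathfrak o/\pi^{n_i}$ is $\lvert\Aut M\rvert^{-1}$ times the
  number of pairs consisting of a nilpotent Lie bracket on $M$ and an
  automorphism of it.
  Up to fixed powers of $p$, both factors are given by Haar measures of sets
  defined by fixed conditions on valuations of polynomials over $\ZZ[\pi]$.
  For large $p$, such measures agree for the two rings, by the transfer
  principle for definable integrals~\cite[\S 9]{CL10}.
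\end{proof}

This yields \eqref{eq:constituents}, and $\rho$ is a constituent of $f(n,\cdot)$
if and only if $f_n$ is not $\rho$-free.
For an object $L$ and $\lambda\in\FF^\times$, define
\begin{align*}
  \Phi_\lambda(L) &= [L,L] + tL + (g-\lambda)L, &
  Z_\lambda(L) &= \{z\in \fz(L) : tz = 0,\ gz = \lambda z\},\\
  r_\lambda(L) &= \dim L/\Phi_\lambda(L), &
  c_\lambda(L) &= \dim \Phi_\lambda(L)/(\Phi_\lambda(L)\cap Z_{\lambda^2}(L)).
\end{align*}
We call $c_\lambda(L)$ the \textbf{defect}.
Note that $r_\lambda(L)>\frac12\dim L$ holds for at most one $\lambda$.
Let $\FF_{(\lambda)}$ be the one-dimensional object with $g=\lambda$.
A superscript ``$+$'' on a counting function will mean that $\lambda = 1$, while
``$-$'' will indicate a sum over all $\lambda\in\FF_q\setminus\{0,1\}$.
Let $\sm^\pm(r,k)$ be the mass of the objects with $r_\lambda = r$ and
$\dim\Phi_\lambda = k$, and put
\[
  \sm(r,k) = \sm^+(r,k) + \sm^-(r+1,k-1) \qquad (r,k\ge 0).
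\]

\section{Large families have small defect}
\label{s:dimension}

In this section, we work over $\CC$ and estimate dimensions of sets of structures
on $\CC^n$.
Fix $A>0$.
We call such sets \textbf{negligible} if their dimension is at most
$\frac2{27}n^3-An^2$ for large $n$.
Implied constants in this section are absolute.
Choosing an adapted basis, or up to $n$ vectors, costs $O(n^2)$ parameters.
If $u,z\ge 0$, $N = u+z$, and $u = \frac23N+x$, then
\begin{equation}
  \label{eq:cubic}
  \tfrac12u^2z = \tfrac2{27}N^3 - \tfrac12x^2(N+x)
  \le \tfrac2{27}N^3-\tfrac16x^2N.
\end{equation}

\begin{lemma}
  \label{lem:determine}
  Fix subspaces $C\subset D\subset\CC^n$ and a finite set $S\subset \CC^n$.
  Consider the nilpotent Lie brackets with derived algebra $D$ and with
  prescribed maps $\ad v$ for $v\in S\cup C$.
  These data determine the subalgebra $H$ generated by $S$ and the centraliser
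  $C_D(S)$.
  The brackets form a set of dimension at most
  $\binom{n-\dim(H+C)}2\dim C_D(S)$.
\end{lemma}
\begin{proof}
  The data determine $H$, $C_D(S)$, and $\ad h$ for all $h\in H$.
  The difference of two of the brackets is a map $\bigwedge^2\CC^n\to D$ which
  is equivariant for the derivations $\ad v$ ($v\in S$) and which vanishes on
  $(H+C)\wedge\CC^n$.
  It thus factors through a fixed module of dimension at most
  $\binom{n-\dim(H+C)}2$.
  All composition factors of this module are trivial, and each contributes at
  most $\dim C_D(S)$ to the dimension of the space of equivariant maps.
\end{proof}

The following is a version of a lemma of Sims~\cite{Sim65}.

\begin{lemma}
  \label{lem:generic}
  Let $\bigwedge^2 L\to W$ be a surjective linear map.
  For general $v_1,\dotsc,v_s\in L$, the images of the $v_i\wedge v_j$ span a
  space of dimension at least $\min(s-1,\dim W)$.
\end{lemma}
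\begin{proof}
  This is clear for $s\le 2$.
  Suppose that the generic dimension is the same for $s\ge2$ and for $s+1$.
  Then replacing one vector of a general $s$-tuple by a general vector does not
  change the span.
  Hence the span contains the image of a general $v\wedge v'$, and it equals $W$.
\end{proof}

For a nilpotent Lie algebra $L$ of dimension $n$, write $D=[L,L]$,
$Z = D\cap\fz(L)$, $r=\dim L/D$, and $k=\dim D/Z$.

\begin{prop}
  \label{prop:lie}
  There exists $k_0=k_0(A)$ such that the nilpotent Lie brackets with $k>k_0$ or
  $\lvert r-\frac23n\rvert>\frac n{20}$ form a negligible set.
\end{prop}
\begin{proof}
  The bracket is determined by the adjoint maps of $r$ generators.
  As $\frac1{14}<\frac2{27}$, we may assume that $r>n/14$.
  Let $s=\lfloor\epsilon n\rfloor$ for a small absolute constant $\epsilon>0$.

  First, suppose that $k\ge s$.
  Start with $C=D$.
  As long as some $v\in L$ has $\ad(v)|_C$ of rank greater than $\sqrt n$,
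  replace $C$ by its centraliser of $v$.
  We end with $C=C_D(S_0)$, where $\lvert S_0\rvert\le\sqrt n$, and every
  $\ad(v)|_C$ then has rank at most $\sqrt n$.
  The maps $\ad v$ for $v\in S_0\cup C$ therefore depend on $O(n^{5/2})$
  parameters.
  Put $z=\dim C$ and $u = n-z=\frac23n+x$.

  Let $S_1$ consist of $s$ general elements of $L$.
  They are independent modulo $D$.
  Their centraliser in $C$ has codimension at least $\min(s,\dim C/Z)$.
  By Lemma~\ref{lem:generic}, their brackets span at least
  $\min(s-1,\dim D/C)$ dimensions modulo $C$.
  For $S=S_0\cup S_1$, there are thus $a,b\ge0$ with $a+b=s-1$,
  $\dim C_D(S)\le z-a$, and $\dim(H+C)\ge z+s+b$.
  Choose a basis adapted both to $C$ and to a complete central series passing
  through $D$.
  For $v\in S_1$, the matrix of $\ad v$ is strictly triangular, it has image in
  $D$, and it is already known on $C$.
  This leaves at most $uz+\binom u2-\binom r2$ entries.
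  By Lemma~\ref{lem:determine}, up to an error $O(n^{5/2})$, the dimension is at
  most
  \begin{multline*}
    s\bigl(uz+\tfrac12u^2-\tfrac12r^2\bigr)+\tfrac12(u-s-b)^2(z-a)\\
    = \tfrac12u^2z+\tfrac32bux-\tfrac12sr^2+O(s^2n+n^2)
    \le \tfrac2{27}n^3-\tfrac12sr^2+O(s^2n+n^2).
  \end{multline*}
  The last step uses \eqref{eq:cubic} and
  $\frac32bux\le\frac16x^2n+O(s^2n)$.
  For small $\epsilon$, this case is negligible.

  Now suppose that $k<s$.
  Take $C=Z$ and $z=\dim Z$, and let $S$ consist of $k+1$ general elements.
  Then $C_D(S)=Z$ and $\dim(H+Z)\ge \dim D+k+1$.
  The dimension is at most
  \[
    (k+1)(r+k)(z+k)+\tbinom{r-k-1}2z+O(n^2) = \tfrac12r^2z+O(k^2n+n^2).
  \]
  Since $r+z=n-k$, inequality \eqref{eq:cubic} bounds this by
  $\frac2{27}n^3-\frac15kn^2-\frac17x^2n+O(n^2)$ for small $\epsilon$, where now
  $x=r-\frac23(n-k)$.
  The claim follows.
\end{proof}

\begin{prop}
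  \label{prop:stability}
  There exists $c_0=c_0(A)$ such that, outside of a negligible set, each object
  of dimension $n$ admits $\lambda\in\CC^\times$ with $r_\lambda>n/2$ and
  $c_\lambda\le c_0$.
\end{prop}
\begin{proof}
  The maps $t$ and $g$ cost $2n^2$ parameters.
  By Proposition~\ref{prop:lie}, we may thus assume that $k\le k_0$ for a
  constant $k_0\ge1$, and that $\lvert r-\frac23n\rvert\le \frac n{20}$.
  Write $L=V\oplus D'\oplus Z$ with $D=D'\oplus Z$, and let $z=\dim Z$.
  Fix $t$, $g$, and all components of the bracket except for
  $\omega\colon\bigwedge^2V\to Z$.
  This costs $O(k_0n^2)$ parameters.
  Let $\bar t$ and $\bar g$ be the maps induced on $V\cong L/D$.
  The difference of two possible values of $\omega$ satisfies
  \begin{equation}
    \label{eq:omega}
    \omega(\bar gv,\bar gv')=g\,\omega(v,v'),\qquad
    \omega(\bar tv,v')=t\,\omega(v,v').
  \end{equation}
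  As $\binom r2z\le\frac2{27}n^3$, we may discard the cases in which this linear
  system has rank at least $A'n^2$, for a suitable constant $A'$.

  Let $j$ be a large constant.
  Suppose that $v_1,\dotsc,v_j,\bar gv_1,\dotsc,\bar gv_j$ are linearly
  independent, and let $\bar gv'$ run over a basis of a complement of their
  span.
  The elements $\bar gv_i\wedge\bar gv'$ are independent modulo
  $\sum_i v_i\wedge V$, so \eqref{eq:omega} has rank at least $j(r-2j)z$.
  We discard this case, and likewise the analogous one for $\bar t$.

  A maximal independent family of this kind now spans a space $U$ of dimension
  less than $2j$, and $\bar gv\in U+\CC v$ for all $v\notin U$.
  Hence $(\bar g-\lambda)V\subset U$ for some $\lambda$, which is nonzero as
  $\bar g$ is invertible.
  In the same way, the nilpotent map $\bar t$ has rank less than $2j$.
  Let $V_1=\ker(\bar g-\lambda)\cap\ker\bar t$ and $Z_1=Z\cap Z_{\lambda^2}(L)$.
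  Solutions of \eqref{eq:omega} map $\bigwedge^2V_1$ into $Z_1$, which amounts
  to at least $\binom{r-4j}2\dim Z/Z_1$ conditions.
  We may therefore assume that $\dim Z/Z_1$ is bounded.
  Then $r_\lambda\ge r-4j$ and $c_\lambda\le 4j+k_0+\dim Z/Z_1$.
\end{proof}

\section{From one parameter to two}
\label{s:separation}

\subsection{Objects of given defect}

The following is an analogue of a theorem of P.~Hall~\cite{Hal56} on groups with
finite derived subgroup.

\begin{lemma}
  \label{lem:bounded}
  Let $c=c_\lambda(L)$, $Z=\Phi_\lambda(L)\cap Z_{\lambda^2}(L)$, and
  $\bar L=L/Z$.
  Then $Z_\lambda(\bar L)$ has codimension at most $c(c+1)(c+2)$ in $\bar L$.
\end{lemma}
\begin{proof}
  Choose $v_1,\dotsc,v_c\in L$ whose centraliser in $\Phi_\lambda(L)$ is central
  in $L$.
  Let $M$ consist of those $x\in L$ for which $tx$, $(g-\lambda)x$, and all
  $[x,v_i]$ lie in $Z$.
  It has codimension at most $c(c+2)$.
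  For $x,x'\in M$, the element $[x,x']$ commutes with the $v_i$ and is killed by
  $t$ and $g-\lambda^2$, so it lies in~$Z$.
  Those elements of $M$ whose brackets with a fixed complement of $M$ lie in $Z$
  therefore map into $Z_\lambda(\bar L)$.
\end{proof}

Let $\sm^\pm(r,m,c)$ be the mass of the objects of dimension $r+m+c$ with
$r_\lambda=r$ and $c_\lambda=c$.
Put
\[
  \tau(r,m)=\frac{q^{m\binom{r+1}2}}{\gamma_{r+1}\gamma_m}.
\]

\begin{lemma}
  \label{lem:expansion}
  For each $c\ge0$, there are $Q_c^\pm\in\fX[\sx^{\pm1},\sy^{\pm1}]$ such that
  for all $r,m\ge 0$,
  \begin{align*}
    \sm^-(r+1,m,c)&=\tau(r,m)\,Q_c^-(q^r,q^m),\\
    \sm^+(r,m,c)&=\sum_{j=0}^m\frac{\mu_j}{\gamma_j}\,q^{-j(r+m-j)}\,
                  \tau(r,m-j)\,Q_c^+(q^r,q^{m-j}).
  \end{align*}
\end{lemma}
\begin{proof}
  We count $L$ as a central extension of $\bar L$ by $\FF_{(\lambda^2)}^m$,
  where $r_\lambda(\bar L)=r$ and $\dim\Phi_\lambda(\bar L)=c$.
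  Let $H(\bar L)$ be the vector space of classes of central extensions of the
  object $\bar L$ by $\FF_{(\lambda^2)}$, and let
  $h=\dim\Hom(\bar L,\FF_{(\lambda^2)})$.
  Each admissible element of $H(\bar L)^m$ contributes
  $q^{-mh}/(\gamma_m\lvert\Aut\bar L\rvert)$ to the mass.
  There are two conditions for admissibility.

  First, no nonzero element of $\Phi_\lambda(\bar L)\cap Z_{\lambda^2}(\bar L)$
  may lift to $Z_{\lambda^2}(L)$.
  For a subspace $U$ of this intersection, let $H_U\subset H(\bar L)$ be the
  subspace of classes for which all of $U$ does lift.
  By M\"obius inversion, $\sum_U\mu_{\dim U}\,q^{m\dim H_U}$ tuples satisfy the
  first condition.
  Secondly, the kernel of the extension must lie in $\Phi_\lambda(L)$.
  This is automatic if $\lambda\ne1$.
  If $\lambda=1$, then it says that the $m$ classes are linearly independent.
  In that case $h=r$, and we have to replace $q^{m\dim H_U}/\gamma_m$ by
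  \[
    \sum_{j=0}^m\frac{\mu_j\,q^{-j(m-j)}}{\gamma_j\gamma_{m-j}}\,
    q^{(m-j)\dim H_U}.
  \]

  Now write $\bar L=B\times\FF_{(\lambda)}^s$ with
  $Z_\lambda(B)\subset\Phi_\lambda(B)$, and put $d=r_\lambda(B)=r-s$.
  By Lemma~\ref{lem:bounded}, we only need to consider $B$ of dimension bounded
  in terms of $c$.
  The second factor is any complement of $Z_\lambda(\bar L)\cap
  \Phi_\lambda(\bar L)$ in $Z_\lambda(\bar L)$, and $B$ is any complement of it
  containing $\Phi_\lambda(\bar L)$.
  There are thus $q^{s(d+\dim Z_\lambda(B))}$ decompositions.
  Hence we may replace the sum over $\bar L$ with weights
  $1/\lvert\Aut\bar L\rvert$ by a sum over $B$ with weights
  \[
    \frac{q^{-s(d+\dim Z_\lambda(B))}}{\gamma_s\,\lvert\Aut B\rvert}
    =\frac{q^{-(r-d)\dim Z_\lambda(B)}\prod_{i<d}(q^r-q^i)}
          {\gamma_r\,\lvert\Aut B\rvert}.
  \]
  The right-hand side vanishes when $d>r$, as it should.

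  An extension of $\bar L$ by $\FF_{(\lambda^2)}$ is given by its restriction to
  $B$ together with the following free data for lifts $z_1,\dotsc,z_s$ of a
  basis of the second factor: the functionals $[z_i,\cdot]$ on
  $B/\Phi_\lambda(B)$, the scalars $[z_i,z_j]$ for $i<j$, and, if $\lambda=1$,
  the scalars $tz_i$ and $(g-1)z_i$.
  (If $\lambda\neq1$, there are unique lifts with $gz_i=\lambda z_i$, and these
  satisfy $tz_i=0$.)
  Since $U\subset\Phi_\lambda(B)$, membership in $H_U$ only depends on the
  restriction to $B$.
  Thus, up to a summand which only depends on $(B,U,\lambda)$, the dimension of
  $H_U$ is $\binom r2+2r$ if $\lambda=1$, and $\binom r2$ otherwise.
  In the latter case, $h$ only depends on $(B,\lambda)$.
  Summing over the constructible family of triples $(B,U,\lambda)$ and using
  $\gamma_{r+1}=q^r(q^{r+1}-1)\gamma_r$ gives the result.
\end{proof}

With $Q_{-1}^-=0$, define
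$P_C=Q_{C-1}^-+\sum_{j+c=C}\mu_j\gamma_j^{-1}(\sx\sy)^{-j}Q_c^+$ for $C\ge0$.
Then
\begin{equation}
  \label{eq:m_via_P}
  \sm(r,k)=\sum_{m+C=k}\tau(r,m)\,P_C(q^r,q^m).
\end{equation}

\subsection{Ruling out cancellation}

Let $\Delta(N)=\frac2{27}N^3-\frac49N^2$.
If $r+m=N$ and $r=\frac23N+x$, then \eqref{eq:cubic} gives
\begin{equation}
  \label{eq:deg_tau}
  \deg\tau(r,m)=m\tbinom{r+1}2-(r+1)^2-m^2
  \le\Delta(N)-\tfrac16x^2N+O\bigl((\lvert x\rvert+1)N\bigr).
\end{equation}

\begin{lemma}
  \label{lem:theta}
  Let $0\ne P\in\QQ(q)[\sx^{\pm1},\sy^{\pm1}]$.
  For large $N$, the sum $\sum_{r+m=N}\tau(r,m)P(q^r,q^m)$ is nonzero, of degree
  $\Delta(N)+O(N)$.
\end{lemma}
\begin{proof}
  Fix $N_0\in\{0,1,2\}$ and write $N=3u+N_0$, $r=2u+j$, and $m=u+N_0-j$.
  Then
  \[
    \deg\tau(r,m)=D(u)-S(j)u+R(j)
  \]
  for integer-valued polynomials $D(u)=\Delta(N)+O(N)$,
  $S(j)=\frac32j^2+\dotsb$, and $R(j)=-\frac12j^3+\dotsb$.
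  Let $\eta(y)=\prod_{i\ge1}(1-q^{-i}y)$, so that
  $1/\gamma_m=q^{-m^2}\eta(q^{-m})/\eta(1)$.
  The term indexed by $j$ is $q^{D(u)}\eta(1)^{-2}\Psi_j(q^{-u})$, where
  \[
    \Psi_j(y)=q^{R(j)}\,y^{S(j)}\,P(q^jy^{-2},q^{N_0-j}y^{-1})\,
    \eta(q^{-j-1}y^2)\,\eta(q^{j-N_0}y).
  \]

  We claim that the Laurent series $\Psi=\sum_{j\in\ZZ}\Psi_j$ in $y$ is nonzero.
  The coefficient of $y^i$ in $\eta(y)$ has degree $-\binom{i+1}2$.
  Hence each coefficient of $\Psi_j$ has degree at most
  $R(j)+\frac12j^2+O(\lvert j\rvert+1)$.
  Let $v$ be the minimum of $-2a-b$ over the monomials $\sx^a\sy^b$ of $P$.
  The monomials attaining it have distinct values of $a-b$.
  For large $J$, the coefficient of $y^{S(-J)+v}$ in $\Psi_{-J}$ therefore has
  degree $R(-J)+O(J)$.
  This power of $y$ does not occur in $\Psi_j$ for $j<-J$.
  For $j>-J$, its coefficient has degree at most
  \[
    R(-J+1)+\tfrac12J^2+O(J)=R(-J)-J^2+O(J).
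  \]
  This proves the claim.

  Let $v_0$ be the order of $\Psi$ in $y$.
  For a large constant $J_0$, the series $\sum_{\lvert j\rvert\le J_0}\Psi_j$
  also has order $v_0$.
  Its coefficients have degrees bounded from above, so its value at $y=q^{-u}$
  has degree $-v_0u+O(1)$.
  By \eqref{eq:deg_tau}, if $J_0$ is large enough, then all terms of the original
  sum with $\lvert j\rvert>J_0$ have degree less than $D(u)-(v_0+1)u$.
\end{proof}

\begin{prop}
  \label{prop:two_parameters}
  If some $\sm(r,k)$ is not $\rho$-free, then $f_n$ is not $\rho$-free for any
  sufficiently large $n$.
\end{prop}
\begin{proof}
  By \eqref{eq:m_via_P}, there is a least $C_0$ with $(P_{C_0})_\rho\ne0$.
  Apply Proposition~\ref{prop:stability} with $A=C_0+1$; we may assume that
  $c_0\ge C_0$.
  By \eqref{eq:degree}, up to terms of degree at most $\frac2{27}n^3-An^2$, the
  rational function $(f_n)_\rho$ is the sum of the $\sm^\pm(r,m,c)_\rho$ with
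  $r+m+c=n$, $r>n/2$, and $c\le c_0$.
  Expand these using Lemma~\ref{lem:expansion}, and sort the terms by $C$ as in
  the definition of $P_C$.

  By \eqref{eq:deg_tau}, all terms with $C>C_0$ have degree at most
  $\Delta(n-C_0-1)+O(n)$.
  For $C\le C_0$, we may drop the condition $r>n/2$, as this only adds terms of
  degree at most $\frac1{16}n^3+O(n^2)$.
  The terms with $C<C_0$ then add up to zero.
  By Lemma~\ref{lem:theta}, the sum of those with $C=C_0$ has degree
  $\Delta(n-C_0)+O(n)$.
  For large $n$, this exceeds all the other degrees.
\end{proof}

\section{From two parameters to many}
\label{s:cores}

\subsection{Cores}

We now fix $k$ and let $r$ vary.
A \textbf{core} on $K=\FF^k$ consists of $\lambda\in\FF^\times$, subspaces
$E\subset\End(K)$ and $K'\subset K$, and the structure of an object on
$G=K\oplus E$, such that
\begin{equation}
  \label{eq:core}
  [v,y]=v(y)\quad(v\in E,\ y\in K),\qquad
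  \Phi_\lambda(G)\subset K',\qquad
  K=\Phi_\lambda(G)+\fz(K).
\end{equation}
We denote a core simply by $G$.
Let $B(G)$ be the vector space of triples $(\delta,u,\kappa)$, where
$\delta\colon G\to K'$ is a derivation with $\delta K=0$ and $t\delta=0$, where
$u\in K'\cap\fz(G)$ and $\kappa\in K'$, and where
\[
  (g-\lambda^2)\delta x=[\kappa,gx]\quad(x\in G),\qquad (g-\lambda)u=t\kappa.
\]
These are exactly the conditions under which $[z,x]=\delta x$, $tz=u$, and
$gz=\lambda z+\kappa$ turn $G\oplus\FF z$ into an object.
They imply that $\delta G$, $u$, and $\kappa$ lie in $\fz(K)$.
To each core, we attach
\[
  d=\dim E,\qquad \beta=\dim B(G),\qquad a=\dim(Z_{\lambda^2}(G)\cap K'),
\]
and the Laurent polynomial
\[
  w_G(\sx)=\mu_{\dim K/K'}\;q^{a\binom{d+1}2-\beta d}\;\sx^{\beta-ad-k}
  \prod_{i<d}(\sx-q^i).
\]

\begin{lemma}
  \label{lem:cores}
  $\gamma_r\,\sm^\pm(r,k)=\gamma_k^{-1}\sum_Gq^{a\binom r2}w_G(q^r)$, where $G$
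  runs over the cores on $\FF_q^k$ with $\lambda=1$ or $\lambda\ne1$,
  respectively.
\end{lemma}
\begin{proof}
  The mass is $(\gamma_r\gamma_kq^{rk})^{-1}$ times the number of object
  structures on $L=K\oplus\FF_q^r$ with $\Phi_\lambda(L)=K$.
  Let $E$ be the image of the adjoint map $\FF_q^r\to\End(K)$.
  There are $\prod_{i<d}(q^r-q^i)$ linear maps with image $E$.
  For each of them, fix a section and a basis $z_1,\dotsc,z_{r-d}$ of the kernel.

  Given a subspace $K'\subset K$, a structure with $\Phi_\lambda(L)\subset K'$
  consists of a structure on $G=K\oplus E$ satisfying the first two conditions
  in \eqref{eq:core}, an element of $B(G)$ for each $z_i$, and the brackets
  $[z_i,z_j]\in K'$.
  As the $z_i$ centralise $K$, the only remaining requirement is that
  $[z_i,z_j]\in Z_{\lambda^2}(G)$.
  Each $G$ thus extends in $q^{\beta(r-d)+a\binom{r-d}2}$ ways.
  Now apply M\"obius inversion in $K'$.
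  All data involving the $z_i$ take values in $\fz(K)$.
  Hence those $G$ which violate the third condition in \eqref{eq:core} have no
  extension with $\Phi_\lambda(L)=K$, and they may be omitted.
\end{proof}

An \textbf{$s$-marked core} is a core with $a=3$, together with distinct
one-dimensional subspaces $\xi_1,\dotsc,\xi_s$ of $Z_{\lambda^3}(G)\cap K'$.
For any such subspace $\xi$, let
\[
  N_\xi(G)=\{y\in K'\cap\fz(K): ty=0,\ [E,y]\subset\xi,\ (g-\lambda^2)y\in\xi\}.
\]
Summing over $s$-marked cores on $\FF_q^k$, we define Laurent polynomials over
$\fX$ by
\begin{align*}
  \Gamma^\pm_{k,s}(\sx;\su)&=\gamma_k^{-1}\sum w_G(\sx)
     \prod_{i=1}^s\su_i^{\dim N_{\xi_i}(G)},\\
  \Gamma_{k,s}(\sx;\su)&=\sx(q\sx-1)\,\Gamma^+_{k,s}(\sx;\su)
     +\sx^3\,\Gamma^-_{k-1,s}(q\sx;\su).
\end{align*}
By Lemma~\ref{lem:cores}, $\gamma_{r+1}\sm(r,k)$ is a finite sum of terms
$q^{a\binom r2}R_a(q^r)$ with Laurent polynomials $R_a$, and
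$R_3=\Gamma_{k,0}$.

\subsection{Cores fixed by a torus}

Let $e\ge7$ be a prime and let
$K=K_0\oplus\langle x_i:i\in\ZZ/e\rangle$, where $\dim K_0=k$.
The group $\SL_e$ acts on the second summand, and hence on the set of cores on
$K$.
We take $\sigma x_i=x_{i+1}$.

Given a core $G_0=K_0\oplus E_0$ with subspace $K_0'$ and a one-dimensional
subspace $\xi=\langle z\rangle$ of $Z_{\lambda^3}(G_0)\cap K_0'$, we define a
core $G_0*\xi$ on $K$ as follows.
Adjoin elements $x_i$ and $v_i$ for $i\in\ZZ/e$, subject to
\[
  [v_i,x_i]=z,\qquad gx_i=\lambda^2x_i,\qquad gv_i=\lambda v_i,\qquad
  tx_i=tv_i=0,
\]
all other new brackets being zero.
Put $E=E_0\oplus\langle v_i\rangle_i$ and $K'=K_0'\oplus\langle x_i\rangle_i$.
This core is fixed by $T$ and $\sigma$, and it has the same invariant $a$ as
$G_0$.

Let $\eps_i$ be the weight of $x_i$ for the diagonal torus of $\GL_e$.
Differences of weights of $\End(K)$ and weights of structure constants involve at
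most five of the $\eps_i$.
As $e>5$, each $T$-fixed core is therefore graded by $\bigoplus\ZZ\eps_i$, and so
is $B=B(G)$.
We call a $T$-fixed core \textbf{balanced} if the dimensions of the weight spaces
of $E$ and $B$ are invariant under $\sigma$.

\begin{lemma}
  \label{lem:fixed}
  Let $G$ be a balanced core on $K$ with $a=3$, over a field of characteristic
  zero.
  Then either $d+\beta=O(e)$, with a constant depending only on $k$, or
  $G=G_0*\xi$ for a unique pair $(G_0,\xi)$.
  Moreover, each $G_0*\xi$ is balanced, and
  \begin{equation}
    \label{eq:beta}
    \dim B(G_0*\xi)=\dim B(G_0)+e\dim N_\xi(G_0)+\tbinom{e+1}2.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $G_0=K_0\oplus E_0$ be the part of $G$ of weight zero.
  By nilpotency, $[G_0,x_i]=0$ and $tx_i=0$.
  If $E$ had a weight $\eps_j-\eps_i\ne0$, then the translates of this weight
  would form a cycle, again contradicting nilpotency.
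  So $E$ only has weights $0$ and $\pm\eps_i$, each of bounded multiplicity.
  Hence $d=O(e)$, and the weights $0$, $\pm\eps_i$, and $2\eps_i$ contribute
  $O(e)$ to $\beta$.
  The other possible weights of $B$ are $\eps_j\pm\eps_i$ with $i\ne j$, and
  there $u=\kappa=0$.

  Suppose that $\delta\ne0$ has weight $\eps_j-\eps_i$.
  Then $\delta$ vanishes on all weight spaces of $E$ except for $E_{\eps_i}$, and
  $\delta\theta=x_j$ for some $\theta\in E_{\eps_i}$.
  The equations $0=\delta[\theta,b]$ for $b\in G$ show that $x_j$ is central.
  It follows that $x_j\in Z_{\lambda^2}(G)\cap K'$.
  By balance, this holds for all $j$, which contradicts $a=3$.

  We may thus assume that there is $\delta\ne0$ of weight $\eps_i+\eps_j$.
  Identify $E_{-\eps_i}$ with $\Xi_i=[E_{-\eps_i},x_i]\subset K_0$.
  Then $\delta$ is given by functionals $\alpha$ on $\Xi_i$ and $\alpha'$ on
  $\Xi_j$, not both zero, with $\alpha(y)y'=\alpha'(y')y$ for all $y\in\Xi_i$ and
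  $y'\in\Xi_j$.
  As $\dim\Xi_i=\dim\Xi_j$, these spaces are one-dimensional and equal.
  Moreover, $x_i\in K'$ and $gx_i=\lambda^2x_i$.
  Since $G$ is balanced and $e$ is prime, this holds for every $i$, with a common
  space $\Xi_i=\xi=\langle z\rangle$.
  Choose $v_i\in E_{-\eps_i}$ with $[v_i,x_i]=z$.
  Comparing weights, we see that $[v_i,G_0]=0$, $tv_i=0$, and $gv_i=\lambda v_i$.
  Hence $z\in Z_{\lambda^3}(G_0)\cap K'$.

  We claim that $E_{\eps_i}=0$.
  For $\theta\in E_{\eps_i}$, write $[\theta,b]=\theta^*(b)x_i$ for $b\in G_0$,
  and put $y_\theta=[v_i,\theta]\in K_0$.
  By the Jacobi identity,
  \begin{equation}
    \label{eq:ytheta}
    [y_\theta,y]=\theta^*(y)z\qquad(y\in K_0),
  \end{equation}
  so $\theta^*$ vanishes on $K_0\cap\fz(K)$, and in particular on $z$.
  It vanishes on $\Phi_\lambda(G_0)$ too, since $[G_0,x_i]=0$, $tx_i=0$, and
  $\lambda^2[\theta,b]=g[\theta,b]=\lambda[\theta,gb]$.
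  Let $\phi\in E_{\eps_j}$.
  If $j\ne i$, then the Jacobi identity gives $\theta^*(y_\phi)=0$.
  If $j=i$, it gives $\theta^*(y_\phi)=\phi^*(y_\theta)$, whereas
  \eqref{eq:ytheta} gives $\theta^*(y_\phi)=-\phi^*(y_\theta)$.
  Thus $\theta^*$ vanishes on the whole part of weight zero of
  $\Phi_\lambda(G)+\fz(K)$, which is $K_0$ by \eqref{eq:core}.
  So $\theta=0$, and $G=G_0*\xi$.

  It remains to compute $B(G_0*\xi)$.
  Its part of weight zero is $B(G_0)$.
  Each weight $\eps_i+\eps_j$, including those with $i=j$, occurs once, via
  $v_i\mapsto x_j$ and $v_j\mapsto x_i$.
  An element of weight $\eps_i$ has $u=0$, because $x_i$ is not central.
  Put $y=\delta v_i$.
  The conditions on such an element say that $y\in K_0'\cap\fz(K_0)$, $ty=0$,
  \[
    [y,b]+[v_i,\delta b]=0\quad(b\in E_0),\qquad\text{and}\qquad
    (g-\lambda^2)y=\lambda[\kappa,v_i].
  \]
  They have a solution with $\delta b,\kappa\in\langle x_i\rangle$ exactly when
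  $y\in N_\xi(G_0)$, and it is then unique.
  No other weights occur.
\end{proof}

\subsection{Adding a marked point}

\begin{prop}
  \label{prop:marks}
  If all $\sm(r,k)$ are $\rho$-free, then so are all $\Gamma_{k,s}$.
\end{prop}
\begin{proof}
  The sequences $r\mapsto q^{a\binom r2+br}$ are linearly independent over
  $\QQ(q)$, as one sees from their degrees.
  This settles the case $s=0$.

  Suppose that the claim holds for $s$ and all $k$.
  Fix $k$ and let $e$ be a large prime.
  We evaluate $(q^e-1)(\Gamma_{k+e,s})_\rho=0$ at $q=\zeta$.
  At this point, $(q^e-1)/\gamma_{k+e}$ takes the value $1/(e\gamma_k)$, and
  similarly with $k-1$ in place of $k$.
  Partition the marked cores into $\SL_e$-stable varieties on which $d$, $\beta$,
  $\dim K'$, and the $\dim N_{\xi_i}$ are constant, and apply
  Lemma~\ref{lem:localise} to each.
  The unbalanced fixed points contribute nothing, since $\sigma$ freely permutes
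  the possible dimension data of their weight spaces.

  We only retain those monomials in which the exponent of $\sx$ exceeds $e^2/4$
  and the exponents of $\su_1,\dotsc,\su_s$ are less than $e$.
  By Lemma~\ref{lem:fixed}, the first condition selects exactly the cores
  $G_0*\xi$.
  Their marks lie in $K_0$, and $\sigma$ fixes these marked cores.
  We have $N_{\xi_i}(G_0*\xi)=N_{\xi_i}(G_0)$ if $\xi\ne\xi_i$, while the
  dimension grows by $e$ if $\xi=\xi_i$.
  The second condition therefore selects the $(s+1)$-marked cores
  $(G_0;\xi_1,\dotsc,\xi_s,\xi)$.
  By \eqref{eq:beta}, at $q=\zeta$, we have
  \[
    w_{G_0*\xi}(\sx)=\sx^{\binom{e+1}2-4e}\,(\sx^e-1)\,
    \sx^{e\dim N_\xi(G_0)}\,w_{G_0}(\sx),
  \]
  and the factor preceding $w_{G_0}(\sx)$ is invariant under
  $\sx\mapsto\zeta\sx$.
  We conclude that
  \[
    (\Gamma_{k,s+1})_\rho(\sx;\su_1,\dotsc,\su_s,\sx^e)=0
    \qquad\text{at }q=\zeta.
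  \]
  For large $e$, the substitution $\su_{s+1}=\sx^e$ keeps the monomials of
  $\Gamma_{k,s+1}$ distinct.
  Each coefficient of $(\Gamma_{k,s+1})_\rho$ is thus a rational function of $q$
  with infinitely many zeros.
\end{proof}

\section{Main results: Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}
\label{s:proof}

\subsection{Coranks and line arrangements}

Let $N\ge2$, and let $\cJ$ be a set of subsets of $\{1,\dotsc,N\}$, each of size
at least $2$, such that any two indices lie in exactly one member of $\cJ$.
A \textbf{realisation} of $\cJ$ is a tuple of distinct lines
$\Lambda_1,\dotsc,\Lambda_N$ in a projective plane such that the sets
$\{j:\xi\in\Lambda_j\}$, for the intersection points $\xi$, are precisely the
members of $\cJ$.
Let $R_\cJ$ be the scheme of realisations in $\PP^2$.
Put
\[
  n_j=2^{N+1}+2^j,\qquad n_J=\sum_{j\in J}n_j,\qquad h=n_1+\dotsb+n_N.
\]
Then $n_J$ determines $J$, and $n_{J'}\ge n_J$ implies that
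$\lvert J'\rvert\ge\lvert J\rvert$.

\begin{lemma}
  \label{lem:rigid}
  Let $F$ and $Z$ be finite-dimensional complex vector spaces with $\dim Z=3$,
  and let $W\subset F\otimes Z$ be a subspace with $\dim W\le2h$.
  For $\xi\in\PP(Z)$, let $\nu(\xi)=\dim(W\cap(F\otimes\xi))$.
  Suppose that $\nu$ takes the value $0$, takes each value $n_J$ with $J\in\cJ$,
  and takes each value $n_j$ infinitely often.
  Then $\dim W=2h$ and
  \begin{equation}
    \label{eq:W}
    W=\bigoplus_{j=1}^NF_j\otimes\Lambda_j,
  \end{equation}
  where the $F_j\subset F$ are independent subspaces of dimensions $n_j$ and the
  two-dimensional subspaces $\Lambda_j\subset Z$ form a realisation of $\cJ$.
\end{lemma}
\begin{proof}
  The bundle $\mathcal T=(Z\otimes\cO)/\cO(-1)$ on $\PP(Z)$ is a twist of the
  tangent bundle, and it is stable of slope $\frac12$.
  The map $W\otimes\cO\to F\otimes\mathcal T$ has a kernel of dimension
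  $\nu(\xi)$ on the fibre at $\xi$, so it is injective as a map of sheaves.
  The saturation $\mathcal S$ of its image is a subbundle away from finitely many
  points.
  For each $j$, there is an irreducible curve $Y_j$ on which $\nu$ generically
  equals $n_j$.
  The determinant of $W\otimes\cO\to\mathcal S$ vanishes to order at least $n_j$
  along $Y_j$.
  By semistability,
  \[
    h\le\sum_jn_j\deg Y_j\le\deg\mathcal S\le\tfrac12\dim W\le h.
  \]
  Hence each $Y_j$ is a line $\Lambda_j$, and $\mathcal S$ has rank $2h$ and
  slope $\frac12$.
  A saturated subsheaf of the same slope in a polystable bundle is a direct
  summand \cite[\S1.6]{HL10}.
  Thus $\mathcal S=F_0\otimes\mathcal T$ with $\dim F_0=h$, and
  $W\subset F_0\otimes Z$.

  For $z\in Z$, let $M(z)\colon F_0\to(F_0\otimes Z)/W$ send $\phi$ to the class
  of $\phi\otimes z$.
  This is a square matrix of linear forms of size $h$ and corank $\nu$.
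  The divisor of its determinant is therefore $\sum n_j\Lambda_j$.
  In particular, $\nu(\xi)\le\sum_{j:\,\xi\in\Lambda_j}n_j$, with equality if
  $\xi$ lies on at most one of the lines.

  For $J\in\cJ$, choose $\xi_J$ with $\nu(\xi_J)=n_J$, and let $J'$ index the
  lines through $\xi_J$.
  Then $n_{J'}\ge n_J$, whence $\lvert J'\rvert\ge\lvert J\rvert$.
  The $\xi_J$ are distinct, so
  $\sum\binom{\lvert J'\rvert}2\le\binom N2=\sum\binom{\lvert J\rvert}2$.
  It follows that $\lvert J'\rvert=\lvert J\rvert$ and that there are no other
  intersection points.
  Now
  \[
    \sum_J(\lvert J\rvert-1)\,n_{J'}=(N-1)h=\sum_J(\lvert J\rvert-1)\,n_J,
  \]
  so $J'=J$ for all $J$.
  The lines thus realise $\cJ$, and the corank of $M$ equals the multiplicity of
  $\det M$ at every point.

  If $z_0$ lies on none of the lines, then the linear space of matrices
  $M(z_0)^{-1}M(z)$, $z\in Z$, therefore consists of diagonalisable matrices.
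  By a theorem of Motzkin and Taussky~\cite{MT55}, the members of such a space
  commute.
  Their simultaneous eigenspaces $F_j$ have dimensions $n_j$ and satisfy
  $F_j\otimes\Lambda_j\subset W$.
\end{proof}

For fixed $\dim F$, the finite fibres of the functions $\nu$ have bounded size.
We may thus replace ``infinitely often'' by ``at least $s_0$ times'' for some
$s_0$.
The lemma is then a first-order statement, so it holds over $\bar\FF_p$ for
almost all $p$.
The spaces $F_j$ and $\Lambda_j$ are determined by $W$, so they are defined over
$\FF_q$ whenever $W$ is.

\begin{prop}
  \label{prop:realisations}
  If all $\Gamma_{k,s}$ are $\rho$-free, then so is $\#R_\cJ$.
\end{prop}
\begin{proof}
  Let $k=2h+3$, and choose $s_0$ as above for all $\dim F\le k^2+1$.
  For a marked core, write $Z=Z_{\lambda^2}(G)\cap K'$ and
  $Z'=Z_{\lambda^3}(G)\cap K'$.
  Adding $j$ further marks and setting their variables equal to $1$ multiplies
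  each summand of $\Gamma_{k,s}$ by a fixed monic polynomial of degree $j$ in
  $\#\PP(Z')(\FF_q)$.
  By interpolation, the part of $\Gamma_{k,s}$ with $\dim Z'=3$ is therefore
  $\rho$-free.
  We consider the coefficient $\Theta(\sx)$ of a monomial in the $\su_i$ in this
  part.
  We choose $s$ and the monomial so that the exponents are $3$ (once), $3+n_J$
  (once for each $J\in\cJ$), and $3+n_j$ ($s_0$ times for each $j$).

  Let $G$ be a marked core which contributes to $\Theta$.
  Let $\tilde E=E\oplus\FF_qv_0$, where $v_0$ acts on $K$ as $g-\lambda^2$, and
  put
  \[
    K''=\{y\in K'\cap\fz(K):ty=0,\ \tilde Ey\subset Z'\}.
  \]
  The natural map $K''\to\tilde E^*\otimes Z'$ has kernel $Z$, which is
  three-dimensional.
  Its image $W$ satisfies $\dim N_\xi(G)=3+\nu(\xi)$ and $\dim W\le\dim K-3$.
  By Lemma~\ref{lem:rigid}, $\dim W=2h$.
  This excludes $\lambda\ne1$, because then $\dim K=k-1$.
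  Hence $\lambda=1$, $Z'=Z$, and $K''=K'=K$.
  Moreover, $W\cong K/Z$ is as in \eqref{eq:W}.

  We show that $\Theta=\Pi\cdot\#R_\cJ$ for some nonzero
  $\Pi\in\QQ(q)[\sx^{\pm1}]$, which will complete the proof.
  Fix $Z\subset K$ and a realisation $(\Lambda_j)$ in $\PP(Z)$.
  We have to check that the weighted number of contributing marked cores is given
  by a nonzero Laurent polynomial which does not depend on these choices.

  Since $E$ acts faithfully on $K$, we have $d\in\{h-1,h\}$.
  After choosing a basis of $E$, the action of $\tilde E$ on $K$ is specified by
  independent subspaces $F_j\subset\tilde E^*$ of dimensions $n_j$ whose sum maps
  onto $E^*$, and by an isomorphism $K/Z\to\bigoplus F_j\otimes\Lambda_j$.
  The number of possibilities is a polynomial in $q$ which only depends on $d$ and
  the $n_j$.
  We have $\nu(\xi)=\sum_{j:\,\xi\in\Lambda_j}n_j$, so the number of choices of
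  the marks is a nonzero polynomial in $q$ which only depends on $\cJ$ and $s_0$.

  The Lie algebra $K$ is abelian and $tK=0$.
  View $K$ as a module over the abelian Lie algebra $\tilde E$.
  The rest of the structure of $G$ consists of an arbitrary map
  $t|_E\colon E\to Z$ and a $2$-cocycle $\omega\colon\bigwedge^2\tilde E\to K$,
  where $\omega(v,v')=[v,v']$ and $\omega(v_0,v)=(g-1)v$ for $v,v'\in E$.
  Similarly, an element of $B(G)$ consists of $u\in Z$ and a $1$-cocycle, given
  by $v\mapsto\delta v$ and $v_0\mapsto-\kappa$.
  The image of the differential on $i$-cochains is
  \[
    \sum_j\Bigl(F_j\wedge{\textstyle\bigwedge^i}\tilde E^*\Bigr)\otimes\Lambda_j
    \;\subset\;{\textstyle\bigwedge^{i+1}}\tilde E^*\otimes Z.
  \]
  Choose a basis of $\tilde E^*$ adapted to the $F_j$.
  Since any two of the $\Lambda_j$ span $Z$, a monomial in
  $\bigwedge^{i+1}\tilde E^*$ contributes $0$, $2$, or $3$ to the dimension of
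  this image, according to whether it involves none, one, or several of the
  $F_j$.
  The dimensions of the spaces of cocycles, and hence also $w_G$, thus only depend
  on $d$ and the $n_j$.
  This gives $\Pi$.
  It is nonzero because the case $d=h$ does occur and because all the $w_G(\sx)$
  in question have positive leading coefficient.
\end{proof}

\subsection{Completing the proofs}

We use the following weak form of Mn\"ev's theorem, proved by von Staudt's
classical constructions; cf.\ \cite{Mne88,BB03}.

\begin{lemma}
  \label{lem:mnev}
  The functions $\#R_\cJ$ span $\fX$ over $\QQ(q)$.
\end{lemma}
\begin{proof}
  It suffices to treat $\#Y$ for affine $Y$.
  After introducing further variables, we may define $Y$ by equations of the forms
  $z=1$, $z+z'=z''$, and $zz'=z''$.
  A projective frame in $\PP^2$ determines affine coordinates, and we encode a
  scalar $z$ by the point $(z,0)$.
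  Let $\Lambda$ be the line through $(0,0)$ and $(z,1)$.
  Its parallel through $(z',0)$ meets the horizontal line through $(1,1)$ in
  $(z+z',1)$, and $\Lambda$ meets the horizontal line through $(z',z')$ in
  $(zz',z')$.
  For all values of $z$ and $z'$, each point needed here, including the points at
  infinity and the vertical projections, is the intersection of two distinct
  lines which each join two distinct earlier points.

  Hence $\#\PGL_3\cdot\#Y$ counts the tuples of points of $\PP^2$ satisfying a
  fixed Boolean combination of equalities and collinearities.
  Partition these tuples according to exactly which points coincide and which
  triples are collinear.
  By projective duality, each nonempty part is counted by some $\#R_\cJ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  If all $\sm(r,k)$ were $\rho$-free, then Propositions~\ref{prop:marks}
  and~\ref{prop:realisations} and Lemma~\ref{lem:mnev} would show that every
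  element of $\fX$ is $\rho$-free.
  This is false for $\#Y$.
  Now apply Proposition~\ref{prop:two_parameters} and Lemma~\ref{lem:transfer}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  Let $\rho$ be the first cohomology of an elliptic curve over $\QQ$ without
  complex multiplication.
  Its image is Zariski dense in $\GL_2$ by \cite{Ser72}.
  Let $n$ be so large that $\rho$ is a constituent of $f(n,\cdot)$, and suppose
  that polynomials $g_1,\dotsc,g_s$ as in the statement exist.

  Let $\chi$ be the character with $\chi(\Frob_p)=p$, and let $\mathbf G$ be the
  Zariski closure of the image of $\chi\oplus\bigoplus\rho_i$, with the $\rho_i$
  as in \eqref{eq:constituents}.
  Let $b$ be a common denominator of the $c_i$.
  The regular function $\varphi=\sum(bc_i)(\chi)\tr\rho_i$ on $\mathbf G$ is a
  linear combination of distinct irreducible characters, one of which belongs to a
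  Tate twist of $\rho$.
  By Chebotarev's theorem, $\prod_j(\varphi-(bg_j)(\chi))$ vanishes on
  $\mathbf G$.
  On each connected component, $\varphi$ is therefore a function of $\chi$.
  It is thus invariant under translation by the derived group $\mathbf N$ of the
  identity component.
  By the linear independence of matrix coefficients, $\mathbf N$ acts trivially in
  $\rho$.
  But $\mathbf N$ maps onto $\SL_2$, a contradiction.
\end{proof}

\end{document}
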